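\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}

\title[Twisted Fermat equations with prime power exponents]{Congruences
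modulo prime powers and twisted Fermat equations with a trivial solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a congruence modulo prime powers between the Galois
representations attached to an arbitrary solution and to a trivial solution
of a twisted Fermat equation $ax^n+by^n+cz^n=0$. For all nonzero integers
$a,b,c$ and every odd regular prime $\ell$, we deduce an effective bound for
the powers $n$ of $\ell$ that admit a nontrivial solution. This includes the
case $a+b+c=0$, where the trivial solution obstructs the modular method.
\end{abstract}

\maketitle

\section{Introduction}

The proof of Fermat's Last Theorem \cite{Wiles}, \cite{TW} led to a general
strategy for the twisted Fermat equation
\begin{equation}\label{eqn fermat}
ax^n+by^n+cz^n=0,
\end{equation}
where $a,b,c$ are nonzero integers. Call a solution in coprime integers
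\emph{trivial} if $x,y,z\in\{0,\pm1\}$. One expects that all solutions are
trivial once $n$ is large. The strategy is to attach a Frey curve to a
solution, lower the level, and rule out each newform that remains; see
\cite{Kraus}, \cite{HK}. Dahmen and Yazdani \cite{DY} extended it to prime
power exponents, and used it to settle $n=9$ for five equations. It breaks
down when $a+b+c=0$, for instance for
\[ x^n+2y^n=3z^n. \]
The solution $(1,1,1)$ then produces a newform that can never be ruled out,
and it also defeats every local argument. For $x^n+y^n=2z^n$, Darmon and
Merel \cite{DM} got around this because the newform has complex
multiplication; see \cite{CPV} for recent conditional work on that situation.

If $n$ runs through the powers of one prime, Faltings' theorem
\cite{Faltings83} shows that only finitely many $n$ admit a nontrivial
solution (compare \cite{Filaseta}). It gives no bound for them, and neither do
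estimates for the number of rational points such as \cite{YYZ}. As far as we
know, no effective bound has been proved even for the equation displayed
above.

This paper supplies one. We first show that the Galois representations
attached to a solution are congruent, modulo a high prime power, to those
attached to a trivial solution. This takes the place of level lowering, and it
holds for a large class of representations that need not be modular. We then
apply it to a family of Jacobians whose bad primes, unlike those of a Frey
curve, do not depend on the solution. There a deep congruence forces an
isogeny, and an isogeny bounds the height. The outcome is that, for arbitrary
$a,b,c$ and an odd regular prime $\ell$, all solutions of (\ref{eqn fermat})
are trivial as soon as
\[ n=\ell^m\geq(\ell\log H)^{\kappa w},\qquad H=\max(|a|,|b|,|c|,3). \]
Here $\kappa$ is an effective absolute constant, and $w$ is an explicit
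$\ell$-adic invariant of the coefficients. For fixed $\ell$ it is always
$O(\log H)$ and usually $O(\log\log\log H)$. For comparison, the $abc$
conjecture predicts $n=O(\log H)$. For irregular $\ell$ we get an effective
bound provided that finitely many specified $\ell$-adic zeta values are
nonzero. We do not settle the case of large prime exponents.

Section \ref{section congruences} contains the congruence, Theorem
\ref{thm congruence}. Section \ref{section jacobians} studies the family of
Jacobians. In Section \ref{section fermat} we combine the two to prove the
main result, Theorem \ref{thm main}. Section \ref{section limits} explains
what the method leaves open.

\section{Congruences modulo prime powers}\label{section congruences}

Throughout, $a,b,c$ are nonzero integers, $\ell$ is an odd prime, $v$ is the
$\ell$-adic valuation with $v(\ell)=1$, and $n=\ell^m$. We write $C_n$ for the
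projective curve (\ref{eqn fermat}), and put
\[ H=\max(|a|,|b|,|c|,3),\qquad N=\ell|abc|. \]
For $j\geq1$, let $f_j$ be the maximum of $v(q^j-1)$ over the primes
$q\neq\ell$ dividing $abc$, with $f_j=0$ if there are none.

\begin{definition}\label{defn w}
Let $w$ be the least integer $\geq\log\ell$ such that
\begin{itemize}
\item $f_1+\dots+f_{\ell-1}\leq w$,
\item $v(a\xi_1+b\xi_2+c\xi_3)\leq w$ whenever $\xi_1,\xi_2,\xi_3\in\Z_\ell$
satisfy $\xi_i^\ell=\xi_i$ and the sum is nonzero.
\end{itemize}
\end{definition}

In particular $v(a),v(b),v(c)\leq w$. We have $f_j\leq j\log H$, and the sums
in the second condition are algebraic integers of norm at most
$(3H)^{\ell-1}$. Hence
\begin{equation}\label{eqn w}
w\leq\ell^2\log H.
\end{equation}

Let $A_\infty$ be the Galois group of the maximal unramified abelian
pro-$\ell$ extension of $\Q(\mu_{\ell^\infty})$. For $j\geq2$, define
$e_j\in\Z_{\geq0}\cup\{\infty\}$ by letting $\ell^{e_j}$ be the exponent of
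\[ \Hom_{G_\Q}\bigl(A_\infty,\Q_\ell/\Z_\ell(j)\bigr). \]
If $\ell$ is regular, then $A_\infty=0$ by a theorem of Iwasawa
\cite[Chapter 10]{Washington}, so all $e_j$ are zero.

In this section and the next we assume that
\begin{itemize}
\item $C_n$ contains the point $P=(1:1:1)$ (\emph{case I}) or the point
$P=(0:1:1)$ (\emph{case II}),
\item $Q=(x:y:1)\in C_n(\Q)$ is different from $P$, but congruent to $P$
modulo $\ell$.
\end{itemize}
Put $\alpha=-a/c$ and $\beta=-b/c$. Thus $\alpha+\beta=1$ in case I and
$\beta=1$ in case II. Since $n$ is odd and $Q\neq P$, we have $x\neq0$ and
$y\neq1$. Let $U=\PP^1-\{0,1,\infty\}$, and define $t\in U(\Q)$ by
\[ t=\alpha x^n,\qquad 1-t=\beta y^n. \]
The point $P$ gives a base point $o$ of $U$. In case I it is the rational
point $\alpha$. In case II it is the tangential base point $\alpha T$ at $0$
\cite[\S15]{Deligne}. This is a point with values in the field of Puiseux
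series in $T$ over $\Qbar$, on which $G_\Q$ acts through the coefficients.
For a lisse sheaf $\calF$ on $U_\Q$, the stalks $\calF_o$ and $\calF_t$ are
representations of $G_\Q$.

\begin{theorem}\label{thm congruence}
Let $\calF$ be a lisse sheaf of free $\Z_\ell$-modules of rank $\rho\geq1$ on
$U_\Q$, whose geometric monodromy group is pro-$\ell$. Let $r\geq1$, and put
\[ k=\rho r,\qquad s=r+\sum_{j=2}^k(f_{j-1}+e_j),\qquad
\delta=s+\lceil\log_2(k+1)\rceil. \]
If $m\geq2(w+\delta)$, then there is an isomorphism of $G_\Q$-modules
\[ \calF_o/\ell^r\simeq\calF_t/\ell^r \]
that commutes with all endomorphisms of $\calF$ over $U_{\Qbar}$.
\end{theorem}

\begin{remark}
The conclusion has the same shape as level lowering modulo $\ell^r$ in
\cite{DY}. Here no irreducibility or uniqueness is assumed, and the
representation at the lower level is known in advance.

The proof follows Kim \cite{Kim} in studying the torsor of paths from $o$ to
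$t$ through the Galois cohomology of Tate twists. Like Faltings
\cite{Faltings07}, we linearize by passing to the group algebra. The
difference is that $t$ is not integral away from $N$. The torsor is therefore
unramified only modulo a power of $\ell$, and we have to control the torsion
at every step.
\end{remark}

We need three lemmas, dealing with the primes not dividing $N$, the prime
$\ell$, and the passage from local to global.

\begin{lemma}\label{lem unramified}
Let $\calG$ be a finite locally constant sheaf on $U_{\Z[1/N]}$ whose
geometric local monodromy at each of $0,1,\infty$ has order dividing $n$.
Then $\calG_o$ and $\calG_t$ are unramified at all primes not dividing $N$.
\end{lemma}

\begin{proof}
Equation (\ref{eqn fermat}) defines a smooth proper curve $\mathcal{C}$ over
$\Z[1/N]$. The function $\alpha(x/z)^n$ maps the open set $xyz\neq0$ to $U$,
and has ramification index $n$ along the complement. By Abhyankar's lemma and
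purity of the branch locus, the pullback of $\calG$ extends to a locally
constant sheaf on $\mathcal{C}$. Its stalks at $P$ and $Q$ are $\calG_o$ and
$\calG_t$; in case II, note that $x/z=T^{1/n}$ is a local parameter at $P$.
By properness, both points extend to sections over $\Z[1/N]$.
\end{proof}

The next lemma is a simple case of a principle due to Dwork and Robba
\cite{DR}.

\begin{lemma}\label{lem disc}
Let $\Gamma$ be a finite group having a normal series of length $\delta$ whose
quotients are elementary abelian $\ell$-groups. Let $i\in\Z$. Then every
\'etale $\Gamma$-torsor over the disc $v(u)\geq i$ over $\C_\ell$ is trivial
over the disc $v(u)\geq i+2\delta$.
\end{lemma}

\begin{proof}
The ring of analytic functions on a closed disc is a principal ideal domain.
A $\Z/\ell\Z$-torsor is therefore obtained by taking the $\ell$-th root of a
unit $\phi$, and we may assume $\phi(0)=1$. Then $\phi-1$ has sup norm less
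than $1$ and vanishes at $0$. So $v(\phi-1)\geq2>\ell/(\ell-1)$ on the disc
$v(u)\geq i+2$, and the binomial series for $\phi^{1/\ell}$ converges there.
Thus on this smaller disc the structure group reduces to the next term of the
series, and we conclude by induction.
\end{proof}

Let $G$ be the Galois group of the maximal extension of $\Q$ unramified at the
primes not dividing $N$, and let $G_\ell\subset G$ be a decomposition group at
$\ell$. For a finite $G$-module $M$, let $Z(M)$ be the group of continuous
$1$-cocycles $G\to M$ that vanish identically on $G_\ell$. The functor $Z$ is
left exact.

\begin{lemma}\label{lem cocycles}
For $j\geq2$ and $s\geq1$, the group $Z(\Z/\ell^s\Z(j))$ is killed by
$\ell^{f_{j-1}+e_j}$.
\end{lemma}

\begin{proof}
Let $G'\subset G$ be the subgroup fixing $\Q(\mu_{\ell^\infty})$. This field
is totally ramified at $\ell$, so $G=G'G_\ell$. Let $\varphi$ be a cocycle in
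the group under consideration. Its restriction to $G'$ is a $G$-equivariant
homomorphism.

Let $q\neq\ell$ be a prime dividing $N$. A Frobenius element at $q$ acts as
$q$ on tame inertia and as $q^j$ on $\Z/\ell^s\Z(j)$. Hence $q^j-q$ kills the
restriction of $\varphi$ to inertia at $q$. It follows that
$\ell^{f_{j-1}}\varphi$ vanishes on every inertia subgroup of $G'$, including
those above $\ell$. Its restriction to $G'$ thus factors through $A_\infty$,
and is killed by $\ell^{e_j}$. Finally, a cocycle that vanishes on $G'$ and on
$G_\ell$ is zero.
\end{proof}

Let $\Pi$ be the maximal pro-$\ell$ quotient of $\pi_1(U_{\Qbar},o)$, a free
pro-$\ell$ group of rank $2$. Let $R=\Z_\ell[[\Pi]]$, with augmentation ideal
$I$. The pro-$\ell$ paths from $o$ to $t$ form a right $\Pi$-torsor $\Pi_t$
with an action of $G_\Q$. So $R_t=\Z_\ell[[\Pi_t]]$ is a free right $R$-module
of rank one. For $0\leq j\leq k+1$ put
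\[ E^j=R_tI^j/R_tI^{k+1},\qquad E=E^0. \]
The augmentation identifies $E/E^1$ with $\Z_\ell$. Because $\Pi$ is free, we
have isomorphisms of Galois modules
\begin{equation}\label{eqn graded}
E^j/E^{j+1}\simeq I^j/I^{j+1}\simeq(\Pi^{\mathrm{ab}})^{\otimes j}
\simeq\Z_\ell(j)^{2^j}\qquad(1\leq j\leq k).
\end{equation}

\begin{proposition}\label{prop path}
Let $r,k,s,\delta$ be as in Theorem \ref{thm congruence}, and assume that
$m\geq2(w+\delta)$. Then $E/\ell^rE$ contains an element of augmentation $1$
that is fixed by $G_\Q$.
\end{proposition}

\begin{proof}
Put $\overline{R}=R/(\ell^s,I^{k+1})$ and $\overline{E}{}^j=E^j/\ell^sE^j$. By
(\ref{eqn graded}), the $\overline{E}{}^j$ form a filtration of
$\overline{E}=E/\ell^sE$. Let $\Pi$ act on $\overline{R}$ by left
multiplication and $G_\Q$ through its action on $\Pi$. This defines a finite
locally constant sheaf $\calE$ on $U_\Q$, with $\calE_o=\overline{R}$ and
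$\calE_t=\overline{E}$. The augmentation is a map from $\calE$ to the constant
sheaf $\Z/\ell^s\Z$.

The geometric monodromy group $\Gamma$ of $\calE$ lies in $1+(\ell,I)$.
Consider the chain of ideals
\[ (\ell,I)\supset(\ell,I^2)\supset(\ell,I^4)\supset\dots\supset(\ell)
\supset(\ell^2)\supset\dots\supset(\ell^s)=0 \]
in $\overline{R}$. The successor of each ideal $\mathfrak{a}$ contains
$\mathfrak{a}^2+\ell\mathfrak{a}$. So $\Gamma$ has a normal series of length
$\delta$ with elementary abelian quotients. In particular its exponent divides
$\ell^\delta$.

\smallskip
\emph{Step 1: the action of $G_\Q$ on $\overline{E}$ factors through $G$.}
Let $p\nmid N$ be a prime. By the specialization theorem
\cite[Expos\'e XIII]{SGA1}, $\Pi$ is also the pro-$\ell$ fundamental group of
$U$ over the strict henselization of $\Z_p$. The base point $o$ is
$p$-integral, since $\alpha$ and $\beta$ are units at $p$. Hence $\calE$
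extends to $U_{\Z[1/N]}$. As $m\geq\delta$, Lemma \ref{lem unramified}
applies.

\smallskip
\emph{Step 2: some $\gamma\in\overline{E}$ of augmentation $1$ is fixed by
$G_\ell$.} Map the disc $\Delta=\{v(u)\geq w+1\}$ over $\Q_\ell$ to $\PP^1$ by
\[ u\mapsto\alpha+u\quad\text{in case I},\qquad
u\mapsto\alpha u^{\ell^\delta}\quad\text{in case II}. \]
We have $|v(\alpha)|,|v(\beta)|\leq w$. So $\Delta$ is mapped into $U$, except
for the point $u=0$ in case II. The pullback of $\calE$ extends over that
point, because $\ell^\delta$ kills $\Gamma$. In both cases we get a locally
constant sheaf on $\Delta$ with stalk $\calE_o$ at $0$.

The point $t$ is the image of $u_Q=\alpha(x^n-1)$ in case I, and of
$u_Q=x^{\ell^{m-\delta}}$ in case II. These have valuation at least $m+1-w$
and $\ell^{m-\delta}\geq3(m-\delta)$ respectively. Either way
\[ v(u_Q)\geq w+1+2\delta. \]
By Lemma \ref{lem disc}, the sheaf is constant over $\C_\ell$ on the disc
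$v(u)\geq w+1+2\delta$. Evaluating its sections at the $\Q_\ell$-points $0$
and $u_Q$ gives a $G_\ell$-equivariant isomorphism
$\overline{R}\simeq\overline{E}$, which respects the augmentation. Take for
$\gamma$ the image of $1$.

\smallskip
\emph{Step 3: $\gamma$ is fixed by $G$ modulo $\overline{E}{}^2$.} The pushout
of $\Pi_t$ to $\Pi^{\mathrm{ab}}/n\simeq\mu_n^2$ is the Kummer torsor of
$n$-th roots of
\[ (t/\alpha,\,(1-t)/\beta)=(x^n,y^n), \]
so it is trivial. Since $m\geq s$, a path lifting a rational point of this
torsor gives a $G$-fixed element $\gamma_1$ of $\overline{E}/\overline{E}{}^2$
of augmentation $1$. Now $\gamma-\gamma_1$ is a $G_\ell$-fixed element of
$\overline{E}{}^1/\overline{E}{}^2\simeq\mu_{\ell^s}^2$. It is zero, because
$\Q_\ell$ contains no nontrivial $\ell$-th root of unity.

\smallskip
By these three steps, the cocycle $\varphi(\sigma)=\sigma\gamma-\gamma$ lies
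in $Z(\overline{E}{}^2)$. Left exactness, (\ref{eqn graded}) and Lemma
\ref{lem cocycles} show that this group is killed by $\ell^{s-r}$. As
$\overline{E}$ is free over $\Z/\ell^s\Z$, the values of $\varphi$ lie in
$\ell^r\overline{E}$. Thus $\gamma$ is fixed modulo $\ell^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm congruence}]
A pro-$\ell$ group acts unipotently on $\calF_o/\ell$. So
$I^\rho\calF_o\subset\ell\calF_o$, and $I^k$ kills $\calF_o/\ell^r$. Transport
along paths therefore gives a $G_\Q$-equivariant map
\[ E/\ell^rE\longrightarrow\Hom(\calF_o/\ell^r,\calF_t/\ell^r). \]
Every homomorphism in its image commutes with the geometric endomorphisms of
$\calF$. An element of augmentation $1$ is a path times a unit of the local
ring $R$, so it maps to an isomorphism. Now apply Proposition
\ref{prop path}.
\end{proof}

\section{A family of Jacobians}\label{section jacobians}

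In this section we introduce the sheaf to which Theorem \ref{thm congruence}
will be applied. Put $d=\ell$ if $\ell\geq5$ and $d=9$ if $\ell=3$. We assume
$m\geq2$, so that $d\mid n$. For a point $\tau$ of $U$, let $D_\tau$ be the
smooth projective model of
\[ Y^d=X(X-1)(X-\tau), \]
and let $J_\tau$ be its Jacobian. The genus is $g=\ell-1$ if $\ell\geq5$, and
$g=7$ if $\ell=3$. The $J_\tau$ form an abelian scheme over $U_{\Z[1/\ell]}$,
and we write $\calT$ for its $\ell$-adic Tate module. The group $\mu_d$ acts
on it over $K=\Q(\mu_d)$. Hypergeometric families of this kind were used for
Fermat equations by Darmon \cite{Darmon}, and for effective height bounds by
Alp\"oge \cite{Alpoge}.

From now on, the constants $\kappa,\kappa_0,\kappa_1$ and those implied by
$O(\cdot)$ are absolute and effectively computable, unless we say otherwise.

\begin{lemma}\label{lem monodromy}
The geometric monodromy group of $\calT$ is pro-$\ell$.
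\end{lemma}

\begin{proof}
We work over $\Qbar$. Let $V_\tau=\mathbb{A}^1-\{0,1,\tau\}$, and let
$\pi:D_\tau^\circ\to V_\tau$ be the $\mu_d$-torsor given by the equation
above. Since $\mu_d$ is an $\ell$-group, $\pi_*\F_\ell$ is a successive
extension of constant sheaves on the total space of the family $(V_\tau)$.
Monodromy acts trivially on $H^1(V_\tau,\F_\ell)$, which is spanned by the
Kummer classes of $X$, $X-1$ and $X-\tau$. It therefore acts unipotently on
$H^1(D_\tau^\circ,\F_\ell)$, and on its subspace $H^1(D_\tau,\F_\ell)$.
\end{proof}

\begin{lemma}\label{lem reduction}
Let $F$ be a complete discretely valued field with uniformizer $\varpi$ and
algebraically closed residue field of characteristic different from $\ell$.
Let $\tau\in U(F)$, and assume that
$\nu=\max(|v_\varpi(\tau)|,|v_\varpi(1-\tau)|)$ is positive. Then $D_\tau$ has
a stable model over $F(\varpi^{1/d})$. Its special fiber consists of the
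smooth projective models of
\[ Y^d=X^2(X-1)\quad\text{and}\quad Y^d=X(X-1), \]
meeting in one node, with local equation $\xi\eta=\varpi^{\nu/d}$. In
particular $J_\tau$ has good reduction over $F(\varpi^{1/d})$.
\end{lemma}

\begin{proof}
All elements of $F$ become $d$-th powers in $F(\varpi^{1/d})$. Over this field
the substitutions $X\mapsto1-X$ and $X\mapsto\tau X$ identify $D_\tau$ with
$D_{1-\tau}$ and $D_{1/\tau}$. So we may assume that $v_\varpi(\tau)=\nu$. The
model $XX'=\tau$ of $\PP^1$ separates the four branch points, and we take its
normalization in $D_\tau$. Away from the node this is a tame cover branched
along disjoint sections, and it reduces to the two curves listed. Both have
positive genus. At the node,
\[ X(X-1)(X-\tau)=X^2(X-1)(1-X') \]
is $X^2$ times a unit. Since $d$ is odd, there is a single point above the
node, with local coordinates satisfying $\xi^d=X$, $\eta^d=X'$ and
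$\xi\eta=\tau^{1/d}$. The dual graph is a tree, which gives the last claim.
\end{proof}

In case I we put $J_o=J_\alpha$. In case II, the lemma shows that
$J_{\alpha T}$ has good reduction over $\Q((T^{1/d}))$, and we let $J_o/\Q$ be
the reduction. In both cases the Tate module of $J_o$ is $\calT_o$.

\begin{corollary}\label{cor good}
The abelian varieties $J_o$ and $J_t$ have good reduction at all primes not
dividing $N$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem reduction} to the completions of $\Qbar(\tau)$ at
$0,1,\infty$. It shows that the local monodromies of $\calT$ have order
dividing $d$. Now use Lemma \ref{lem unramified} for each $\calT/\ell^i$, and
the N\'eron--Ogg--Shafarevich criterion.
\end{proof}

Although $J_t$ has good reduction at the primes of $y$ outside $N$, its height
still sees them. Let $h$ denote the stable Faltings height, in the
normalization of \cite{Faltings84}.

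\begin{lemma}\label{lem heights}
We have
\begin{enumerate}[label=(\roman*)]
\item $h(J_o)\leq\frac{g}{2}\log(dH^6)$,
\item $n\log2-\log H\leq d\,(12h(J_t)+18g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Over $\Qbar$, the variety $J_o$ is the Jacobian of $Y^d=\phi(X)$ with
$\phi=X(X-c)(X+a)$ in case I. In case II it is the product of the Jacobians
for $\phi=X^2(X-1)$ and $\phi=X(X-1)$. The height is additive, so it suffices
to treat one such curve, with $g$ replaced by its genus.

Choose a number field $F$ over which the curve is semistable. The N\'eron
differentials are the global sections of the dualizing sheaf of any regular
proper model. Take a model that dominates the plane one. The trace map then
shows that they are sections of the dualizing sheaf of the affine
hypersurface $Y^d=\phi(X)$ over $\calO_F$. Thus they are $\calO_F$-linear
combinations of the forms
\[ \omega_{ij}=d^{-1}X^iY^{-j}\,\dd X,\qquad i\geq0,\quad 0\leq j<d. \]
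For a polynomial $\psi$, the form $\psi(X)Y^{-j}\dd X$ is holomorphic exactly
when $\deg\psi+1<j\deg\phi/d$ and $\psi$ vanishes to sufficient order at $0$.
So a subset of the $\omega_{ij}$ with $i\leq1$ is a basis of the holomorphic
differentials. Its $\calO_F$-span contains the N\'eron lattice. Hence the
height is at most $-\frac12\log\det\mathcal{M}$, where $\mathcal{M}$ is the
Gram matrix of this basis.

On the unit disc in $\C$ we have $|\phi|\leq(H+1)^2\leq H^3$. For a
holomorphic form $\omega=\sum z_{ij}\omega_{ij}$, integrating over this disc
alone gives
\[ \frac{\sqrt{-1}}{2}\int\omega\wedge\overline{\omega}
=\frac1d\sum_j\int_\C|z_{0j}+z_{1j}X|^2|\phi|^{-2j/d}
\geq\frac{1}{dH^6}\sum_{i,j}|z_{ij}|^2. \]
All eigenvalues of $\mathcal{M}$ are therefore at least $(dH^6)^{-1}$.

(ii) Choose a number field $F$ over which $D_t$ is semistable. The arithmetic
Noether formula \cite{Faltings84}, \cite{MB} reads
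\[ 12h(J_t)=\frac{1}{[F:\Q]}\Bigl(\omega^2
+\sum_{\mathfrak{p}}\delta_{\mathfrak{p}}\log\mathrm{N}\mathfrak{p}
+\sum_{\sigma:F\to\C}\delta_\sigma\Bigr)-4g\log2\pi. \]
Here $\delta_{\mathfrak{p}}$ is the number of nodes in the geometric fiber at
$\mathfrak{p}$ of the minimal regular model. The self-intersection $\omega^2$
is nonnegative \cite{Faltings84}, and the delta invariants satisfy
$\delta_\sigma\geq-2g\log(2\pi^4)$ \cite{Wilms}. For a prime $p\neq\ell$,
Lemma \ref{lem reduction} therefore gives
\[ \frac{|v_p(1-t)|}{d}\log p\leq12h(J_t)+6g\log(2\pi^2)\leq12h(J_t)+18g. \]
Since $y\equiv1\pmod{\ell}$ and $y\neq1$, there is a prime $p\neq\ell$ with
$v_p(y)\neq0$. From $1-t=\beta y^n$ we get
$|v_p(1-t)|\log p\geq n\log2-\log H$.
\end{proof}

It remains to turn a congruence into an isogeny. We use the following form of
the Chebotarev theorem.

\begin{theorem}\label{thm chebotarev}
Let $F/F_0$ be a Galois extension of number fields with $F\neq\Q$. Every
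conjugacy class of $\Gal(F/F_0)$ is the Frobenius class of a prime of $F_0$
that is unramified in $F$ and has norm at most
$(2\log|\mathrm{disc}\,F|)^{\kappa_0}$.
\end{theorem}

\begin{proof}
Cureton and Thorner \cite{CT}, building on \cite{QRH}, prove that no Dedekind
zeta function vanishes in the half-plane of real part greater than $31/32$.
Frei, Sofos and Widmer \cite[Corollary 1.2]{FSW} derive the bound from such a
zero-free half-plane.
\end{proof}

The next proposition is a quantitative form of a lemma of Faltings
\cite{Faltings83}.

\begin{proposition}\label{prop isogeny}
There is a constant $\kappa_1\geq1$ with the following property. Suppose that
$\ell^r\geq(\ell\log H)^{\kappa_1}$, and that there is an isomorphism
$\calT_o/\ell^r\simeq\calT_t/\ell^r$ commuting with $\mu_d\times G_K$. Then
$J_o$ and $J_t$ are isogenous over $K$.
\end{proposition}

\begin{proof}
The group ring $\calO=\Z_\ell[\mu_d]$ is local, with maximal ideal $\mm$ and
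residue field $\F_\ell$. Let $\Lambda$ be the $\calO$-span of the image of
$G_K$ in $\End_\calO(\calT_o)\times\End_\calO(\calT_t)$. If $\ell\geq5$, both
Tate modules are free of rank $2$ over the discrete valuation ring
$\Z_\ell[\zeta_\ell]$, so $\Lambda$ has at most $8$ generators over $\calO$.
If $\ell=3$, it has at most $2\cdot14^2$. In either case
$\#(\Lambda/\mm\Lambda)=\ell^{O(1)}$.

Take the extension of $K$ cut out by $G_K\to(\Lambda/\mm\Lambda)^\times$.
Adjoin to it $\mu_{\ell d}$ and an $\ell$-th root of the product of the primes
dividing $N$, and call the result $F$. Then $F/K$ is Galois of degree
$\ell^{O(1)}$. By Corollary \ref{cor good}, it is ramified exactly at the
primes dividing $N$. The usual bound for the different \cite[\S1]{Serre}
gives
\[ \log|\mathrm{disc}\,F|\leq
[F:\Q]\sum_{p\mid N}\bigl(\log p+\log[F:\Q]\bigr)\leq\ell^{O(1)}\log H. \]
By Theorem \ref{thm chebotarev}, there is a bound $B=(\ell\log H)^{O(1)}$ such
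that the Frobenius elements at the primes $\mathfrak{p}\nmid N$ of norm at
most $B$ cover $\Gal(F/K)$. By Nakayama's lemma they generate $\Lambda$ as an
$\calO$-module.

Let $\sigma$ be one of them, and let $\zeta\in\mu_d$. The $\Z_\ell$-linear
traces of $\zeta\sigma$ on $\calT_o$ and $\calT_t$ are traces of endomorphisms
of the reductions modulo $\mathfrak{p}$. So they are integers, of absolute
value at most $2g\sqrt{B}$. They are also congruent modulo $\ell^r$. For a
suitable $\kappa_1$ we have $\ell^r>4g\sqrt{B}$, and then they are equal.
Hence the two traces agree on all of $\Lambda$, and in particular on $G_K$.
The proposition follows from the semisimplicity and isogeny theorems of
\cite{Faltings83}.
\end{proof}

\section{Twisted Fermat equations}\label{section fermat}

We now drop the assumptions on $P$ and $Q$. A rational point of $C_n$ is
\emph{trivial} if it has homogeneous coordinates in $\{0,\pm1\}$. Recall that
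$w$ was introduced in Definition \ref{defn w}, and that it satisfies
(\ref{eqn w}).

\begin{theorem}\label{thm main}
There is an effectively computable absolute constant $\kappa$ with the
following property. Let $a,b,c$ be nonzero integers, let $\ell$ be an odd
prime, and let $n=\ell^m$.
\begin{enumerate}[label=(\roman*)]
\item If $\ell$ is regular and $n\geq(\ell\log H)^{\kappa w}$, then every
rational point of the curve $ax^n+by^n+cz^n=0$ is trivial.
\item For arbitrary odd $\ell$, the same conclusion holds if
\[ m\geq\kappa wL+2\sum_{2\leq j\leq\kappa\ell L}e_j,
\qquad\text{where}\quad L=\frac{\log(\ell\log H)}{\log\ell}. \]
\end{enumerate}
\end{theorem}

\begin{remark}
The only recent input is Theorem \ref{thm chebotarev}, and effectivity does
not depend on it. The classical estimate of \cite{LMO} gives a prime of norm
at most $|\mathrm{disc}\,F|^{\kappa_0}$. With that estimate the same proof
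gives (ii) with $L$ replaced by $\ell^\kappa\log H$.
\end{remark}

For most equations with $a+b+c=0$, the bound is not far from the one predicted
by the $abc$ conjecture.

\begin{corollary}\label{cor almost all}
Let $\ell$ be an odd regular prime. There is a constant $\kappa(\ell)$ such
that, for all but $o(B^2)$ pairs of positive integers $a,b\leq B$, the
equation
\[ ax^n+by^n=(a+b)z^n \]
has only trivial solutions for every power $n$ of $\ell$ with
$n\geq(\log B)^{\kappa(\ell)\log\log\log B}$.
\end{corollary}

The following lemma reduces the theorem to the situation of the previous
sections.

\begin{lemma}\label{lem local}
Assume that $m\geq w$, and that $|a|,|b|,|c|$ are not all equal. Then every
rational point of $C_n$ is congruent modulo $\ell$ to a trivial point of
$C_n$.
\end{lemma}

\begin{proof}
Let $(x_1,x_2,x_3)$ be a solution in coprime integers. Let $\xi_i\in\Z_\ell$
satisfy $\xi_i^\ell=\xi_i$ and $\xi_i\equiv x_i\pmod{\ell}$. Then
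$x_i^n\equiv\xi_i\pmod{\ell^{m+1}}$. By the definition of $w$, we get
\[ a\xi_1+b\xi_2+c\xi_3=0. \]
At most one of the $\xi_i$ is zero. If one is, the ratio of the other two is a
rational root of unity, and we are done.

Otherwise, view the $\xi_i$ as complex roots of unity. If one of their ratios
is real, then all are, and again we are done. In the remaining case
$a\xi_1,b\xi_2,c\xi_3$ are the sides of a nondegenerate triangle. Its angles
are rational multiples of $\pi$, and their cosines are rational because the
side lengths are integers. So each angle is $\pi/3$, $\pi/2$ or $2\pi/3$.
Their sum is $\pi$, so the triangle is equilateral, which we excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Part (i) is the case of (ii) in which all $e_j$ vanish, so we prove (ii). If
$|a|=|b|=|c|$, it follows from Fermat's Last Theorem. Suppose that this is not
so, and that $Q$ is a nontrivial rational point.

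By Lemma \ref{lem local}, $Q$ is congruent modulo $\ell$ to a trivial point
$P$. We may permute the variables. As $n$ is odd, we may also change the sign
of a variable together with that of its coefficient. Neither operation affects
$H$, $N$ or $w$. So we may assume that $P=(1:1:1)$ or $P=(0:1:1)$.

We apply Theorem \ref{thm congruence} to $\calT$, as Lemma
\ref{lem monodromy} allows, with $r=\lceil\kappa_1L\rceil$. Since $L\geq1$, we
have $r=O(L)$. The rank of $\calT$ is $2g$, so $k=2gr\leq7(\ell-1)r$. If
$j\equiv j_0\pmod{\ell-1}$ with $1\leq j_0\leq\ell-1$, then
$f_j\leq f_{j_0}+v(j)$. Therefore
\[ \sum_{j\leq k}f_j\leq7rw+v(k!)\leq7r(w+1). \]
Also $\log(k+1)=O(w+r)$, because $w\geq\log\ell$. It follows that
\[ 2(w+\delta)\leq O(wL)+2\sum_{j=2}^ke_j\leq m, \]
provided that $\kappa$ is large enough. We obtain an isomorphism
$\calT_o/\ell^r\simeq\calT_t/\ell^r$ that commutes with $G_\Q$ and with
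$\mu_d$. By Proposition \ref{prop isogeny}, $J_o$ and $J_t$ are isogenous over
$K$.

We now use the isogeny estimate of Masser and W\"ustholz, in the explicit form
of Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GR}. It gives an isogeny
$J_o\to J_t$ of degree at most
\[ \Bigl((14g)^{64g^2}[K:\Q]\max\bigl(h(J_o),\log[K:\Q],1\bigr)^2
\Bigr)^{1024g^3}. \]
An isogeny changes the Faltings height by at most half the logarithm of its
degree. With Lemma \ref{lem heights}(i), this gives
$h(J_t)\leq\ell^{O(1)}\log H$. Lemma \ref{lem heights}(ii) then gives
\[ n\leq\ell^{O(1)}\log H. \]
But $n\geq\ell^{\kappa L}=(\ell\log H)^\kappa$, which is a contradiction when
$\kappa$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor almost all}]
In this proof, implied constants may depend on $\ell$. Put $c=-a-b$ and
$W=\lceil2\log\log\log B\rceil$, so that $\ell^W\geq(\log\log B)^2$.

The sums in Definition \ref{defn w} are $a(\xi_1-\xi_3)+b(\xi_2-\xi_3)$, and
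each difference $\xi_i-\xi_3$ is zero or a unit. Such a sum is either
identically zero, or divisible by $\ell^W$ for only $O(B^2\ell^{-W})$ pairs
$(a,b)$.

The primes $q$ with $q^{\ell-1}\equiv1\pmod{\ell^W}$ lie in $\ell-1$ residue
classes modulo $\ell^W$, and they exceed $\ell^{W/(\ell-1)}$. By the
Brun--Titchmarsh inequality, the sum of $1/q$ over those with $q\leq2B$ is
\[ O\bigl(\ell^{-W/(\ell-1)}+\ell^{-W}\log\log B\bigr)=o(1). \]
So only $o(B^2)$ pairs have $ab(a+b)$ divisible by such a prime. For all
remaining pairs $w=O(W)$, and Theorem \ref{thm main}(i) applies.
\end{proof}

\section{Limits of the method}\label{section limits}

Any bound for the exponent has to grow at least like $\log H$, even when
$a+b+c=0$. Indeed, the equation with coefficients
\[ (a,b,c)=(3^n-1,\ 1-2^n,\ 2^n-3^n) \]
has the solution $(2,3,1)$, and $H\leq3^n$.

\begin{remark}
Regularity enters only through the numbers $e_j$. By the main conjecture
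\cite{MW}, $e_j$ is finite for even $j$, and is at most $\max(0,v(B_j/j))$,
where $B_j$ is the Bernoulli number. For odd $j\geq3$ it is at most
$\max(0,v(L_\ell(j,\omega^{1-j})))$, where $\omega$ is the Teichm\"uller
character and $L_\ell$ is the Kubota--Leopoldt $L$-function. Schneider's
conjecture \cite{Schneider} predicts that these values are never zero. For a
given equation and an irregular prime, Theorem \ref{thm main}(ii) involves
only finitely many of them. If they are nonzero, a finite computation confirms
this and yields a bound for $m$. We do not know how to avoid the condition.
\end{remark}

\begin{remark}
The argument needs $m$ to be large, for two reasons. The paths from $o$ to $t$
are known to be unramified, and trivial at $\ell$, only modulo a power of
$\ell$ that is limited by $m$. Part of this precision is then lost in Lemma
\ref{lem cocycles}. For $m=1$ too little is left to apply Proposition
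\ref{prop isogeny}. In particular we prove nothing about $x^p+2y^p=3z^p$ for
large primes $p$.
\end{remark}

\begin{remark}
Lawrence and Venkatesh \cite{LV} also compare the Galois representations at
$\ell$-adically close points of a curve. They obtain finiteness without a
height bound. Our bound comes from a step in the opposite direction:
closeness at $\ell$, together with equality of the Kummer classes, forces the
global representations to agree.

We do not determine $C_n(\Q)$ for a fixed small $n$. An algorithm for this
exists under the Hodge, Tate and Fontaine--Mazur conjectures \cite{AL}. A
height bound for all plane curves of genus at least two, linear in the height
of the equation, is quoted from a formal statement file and used as an
assumption in \cite{Cuboids}. Such a bound would give a weak form of the $abc$
conjecture, and hence more than Theorem \ref{thm main}. We have not seen a
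proof of it, and nothing here depends on it.
\end{remark}

\end{document}
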